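\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\K{\mathcal{K}}
\def\D{\mathcal{D}}
\def\ba{\mathbf{a}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Stability in the covariogram problem]{Concentration of Fourier transforms on caps and logarithmic stability in the covariogram problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Matheron's covariogram problem is stable in dimensions two and three. If two convex bodies satisfy
$$\big||\widehat{1_K}(\xi)|^2-|\widehat{1_H}(\xi)|^2\big|\le\delta,\quad |\xi|\le 1,$$
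in particular if their covariograms are $\delta$-close in $L^1$, then $K$ is within Hausdorff distance $C|\log\delta|^{-c}$ of a translate of $H$ or of $-H$. Here $c>0$ is absolute, $C$ depends only on bounds for the inradii and circumradii, and no regularity is assumed. In $\R^3$ the estimate is optimal apart from the value of $c$, even for smooth bodies close to a ball.

The proof has two ingredients. The first is an $L^2$ tail estimate, uniform over convex bodies, which shows that $\widehat{1_K}(\xi)$ comes from the two caps of depth about $|\xi|^{-1}$ normal to $\xi$. The second is a Harnack-type inequality on the complex zero set of $\widehat{1_K}$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Fourier transform of convex bodies}
Let $K\subset\R^d$ be a convex body with support function $h_K$, and write
$$F_K(\zeta):=\widehat{1_K}(\zeta)=\int_K e^{-ix\cdot\zeta}\,dx,\quad \zeta\in\C^d.$$
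When $\partial K$ is smooth and positively curved, stationary phase gives
\begin{equation}\label{two-term}
F_K(ru)=a_+(u,r)\,e^{-irh_K(u)}+a_-(u,r)\,e^{irh_K(-u)},\quad u\in S^{d-1},\ r\ge1.
\end{equation}
The amplitudes vary slowly in $r$, and $r^{d+1}|a_\pm|^2$ tends to a fixed multiple of the reciprocal Gaussian curvature at the point with normal $\pm u$.

When the curvature may vanish, its role is taken by the caps of depth $1/r$. For surfaces of finite type the upper bound in terms of caps is due to Bruna, Nagel and Wainger \cite{BNW88}. Fan and Liu \cite{FL26} recently obtained a matching lower bound, uniform in the direction, provided at most one principal curvature vanishes. Their idea is to blow the cap up to unit size, so that the rescaled objects form a compact family, and then to combine positivity with a tail estimate that is uniform on this family.

For general convex bodies there is no such pointwise description. Fan and Liu give counterexamples with two vanishing curvatures, and for a polytope and a generic direction all the vertices contribute, not only the two extreme ones. We show that their scheme nevertheless works for every convex body, if the tail is measured in $L^2$ over the directions.

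From now on $d\in\{2,3\}$. Let $\K_M$ be the class of convex bodies with $B(0,1/M)\subset K\subset B(0,M)$, and $\K:=\K_{10}$. For $\eta\ne0$ let $A_\eta$ be the density of the image of $1_K\,dx$ under $x\mapsto x\cdot\eta$, so that $\widehat{A_\eta}(r)=F_K(r\eta)$. To remove low frequencies we use the difference operator with multiplier $\sin^4(kr)$,
$$\D_kA(s):=\frac1{16}\sum_{j=0}^4(-1)^j\binom4j A\big(s+(4-2j)k\big).$$

\begin{thm}\label{thm-tail}
Suppose $K\in\K$, and let $\varrho(u,s)$ be the distance from $s$ to the set $\{h_K(u),-h_K(-u)\}$. Then, for all $R\ge1$,
$$\int_{S^{d-1}}\int_\R\big(1+R\varrho(u,s)\big)^{1/8}\,|\D_{1/R}A_u(s)|^2\,ds\,du\lesssim R^{-d}.$$
\end{thm}

Without the weight, this is a form of the known average decay of $F_K$; see \cite{BHI03}. The weight says that the energy at frequency $R$ sits at depth $O(1/R)$. It gives \eqref{two-term} in a mean square sense, with amplitudes that are nearly constant on intervals of length $o(R)$.

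\subsection{The covariogram problem}
Our application concerns the covariogram $g_K(x):=|K\cap(K+x)|$, whose Fourier transform is $F_K(\zeta)F_K(-\zeta)$, equal to $|F_K|^2$ on $\R^d$. In 1986 Matheron \cite{Mat86} asked whether $g_K$ determines $K$ among convex bodies, up to translations and point reflections. The answer is positive for polygons by Nagel \cite{Nag93}, and for all planar bodies by Averkov and Bianchi \cite{AB09}. Bianchi found counterexamples in every dimension $\ge4$ \cite{Bia05}, and proved uniqueness for polytopes in $\R^3$ \cite{Bia09} and among sufficiently smooth positively curved bodies \cite{Bia16}. Very recently Liu, Lu, Sun and Yang \cite{LLSY26} settled the remaining case $d=3$ affirmatively.

These are uniqueness theorems, and they leave open the stability problem: how close must two bodies be if their covariograms are close? The question arises in the work of Bianchi, Gardner and Kiderlen \cite{BGK11}. Their algorithms recover $K$ from noisy measurements of $g_K$ or $|F_K|$ and converge almost surely, but a rate of convergence requires a stability estimate. Compactness provides only an unspecified modulus of continuity. To our knowledge no quantitative modulus has been known for general convex bodies, even in the plane.

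With $d_{\mathcal H}$ the Hausdorff distance, put
$$\dist(K,H):=\min_{x\in\R^d,\ \pm}d_{\mathcal H}(K,x\pm H).$$

\begin{thm}\label{thm-main}
There is an absolute constant $c>0$ with the following property. Suppose $d\in\{2,3\}$, $K,H\in\K_M$, $0<\delta\le1/2$, and
\begin{equation}\label{data}
\big||F_K(\xi)|^2-|F_H(\xi)|^2\big|\le\delta,\quad\forall\,\xi\in\R^d,\ |\xi|\le1.
\end{equation}
Then
$$\dist(K,H)\le C_M|\log\delta|^{-c}.$$
In particular, this holds whenever $\|g_K-g_H\|_{L^1}\le\delta$.
\end{thm}

By \cite{Bia05}, nothing of this kind holds when $d\ge4$. In dimension three the logarithm cannot be avoided, even if the whole covariogram is known in the uniform norm.

\begin{thm}\label{thm-sharp}
For every large integer $n$ and every $0<\epsilon\le n^{-3}$ there are $K,H\in\K_2$ in $\R^3$, with smooth positively curved boundaries, such that
$$\dist(K,H)\gtrsim\epsilon,\qquad \|g_K-g_H\|_{L^\infty}\lesssim e^{-c\sqrt n},$$
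where $c>0$ is absolute. For each $k$, both boundaries are $O_k(\epsilon n^k)$-close to the unit sphere in $C^k$.
\end{thm}

The choice $\epsilon=n^{-3}$ shows that no modulus in $\R^3$ is better than $|\log\delta|^{-6}$. The choice $\epsilon=e^{-n^{1/4}}$ shows that H\"older stability fails in every $C^\infty$ neighborhood of the ball. We do not determine the best exponent, and we do not know whether the logarithm is needed in the plane.

Theorem \ref{thm-main} is a consequence of the following statement on the entire function
$$X(\zeta):=F_K(\zeta)F_K(-\zeta)-F_H(\zeta)F_H(-\zeta)$$
and the widths $W_K(u):=h_K(u)+h_K(-u)$.

\begin{thm}\label{thm-R}
There are absolute constants $c,R_0>0$ such that, if $K,H\in\K$, $R\ge R_0$, and
\begin{equation}\label{hyp}
|X(\zeta)|\le e^{-R^4}\ \text{ for }\zeta\in\C^d,\ |\zeta|\le10R,\qquad |W_K-W_H|\le R^{-1}\ \text{ on }S^{d-1},
\end{equation}
then $\dist(K,H)\lesssim R^{-c}$.
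\end{thm}

To deduce Theorem \ref{thm-main}, write $\delta=e^{-R^5}$. We may take $R$ large in terms of $M$. Let $X_n$ be the Taylor polynomial of $X=\widehat{g_K}-\widehat{g_H}$ of degree $n=\lceil R^4\rceil$. As the covariograms are supported in $B(0,2M)$,
$$|X(\zeta)-X_n(\zeta)|\le C_M(6M|\zeta|/n)^n,\quad|\zeta|\le R^3.$$
A polynomial of degree $n$ bounded by $1$ on the real unit ball has coefficients bounded by $C^n$. Hence, for $|\zeta|\le R^3$,
$$|X(\zeta)|\le (CR^3)^n\big(\delta+C_M(6M/n)^n\big)\le e^{-2R^4}.$$
A cap of depth $1/y$ has volume at least $c_My^{-d}$, so
$$\log\big(F_K(iyu)F_K(-iyu)\big)=yW_K(u)+O_M(\log y),\quad y\ge2.$$
Taking $y=R^3$ gives $|W_K-W_H|\le R^{-2}$. Now apply to both bodies a linear map which puts a translate of $K$ between $B(0,1)$ and $B(0,3)$, as John's theorem allows. The map and its inverse have norms $O_M(1)$, so the new bodies satisfy \eqref{hyp}. The widths of the new $H$ lie in $[1,7]$, so both bodies have translates in $\K$, and translations do not affect \eqref{hyp}. Thus Theorem \ref{thm-R} implies Theorem \ref{thm-main}.

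Complex zeros were brought into the covariogram problem by Bianchi \cite{Bia16}, building on the asymptotics of Kobayashi \cite{Kob89}. The Fourier--Laplace transform and surface area measures also appear in \cite{LLSY26}. We claim no novelty for this general route, or for uniqueness, although no uniqueness theorem for the covariogram is used below.

The obstacle to stability is the following. If $X=0$, each irreducible component of $\{F_K=0\}$ lies in $\{F_H=0\}$ or in $\{F_{-H}=0\}$. If $X$ is merely small, these sets need not share any component. We therefore attach to each zero of $F_K$ a weight, a truncation of $-\log|F_H|$, and use only that the weight is plurisuperharmonic. By Theorem \ref{thm-tail} the weight is small along directions where the surface area measures of $K$ and $H$ differ, and a Harnack-type inequality spreads this to their span. If $K$ is far from the translates of both $H$ and $-H$, we obtain two planes. In dimension at most three they share a direction, in which $F_K$ then has too few zeros.

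\subsection*{Organization.} Section \ref{sec-tail} contains the proof of Theorem \ref{thm-tail}. Section \ref{sec-zeros} treats weighted zero counts. These are combined in Section \ref{sec-R} to prove Theorem \ref{thm-R}. The bodies in Theorem \ref{thm-sharp} are constructed in Section \ref{sec-example}.

\subsection*{Notation.} Constants in $\lesssim$ and $O(\cdot)$ are absolute unless indicated by a subscript. We write $\sigma$ for surface measure, $n(x)$ for the outer normal, and $S_K$ for the surface area measure, the image of $\sigma|_{\partial K}$ under $n$. The Poisson kernel is $P_y(x):=y/(\pi(x^2+y^2))$, and $dA$ is area measure on $\C$.

\section{Proof of Theorem \ref{thm-tail}}\label{sec-tail}

\subsection{A Plancherel formula with a rate}
Asymptotics of the following type go back to Agmon and H\"ormander \cite{AH76}. We need an error term that is uniform on $\K$.

\begin{lem}\label{lem-planch}
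Let $K\in\K$, let $\phi\in C^1(\R^d)$ be real with $|\phi|+|\nabla\phi|\lesssim1$ on $K$, and let $b\in C_0^\infty(\{0<|\xi|<5\})$. Put $\tilde b:=|\xi|^{-2}b$. Then, for $R\ge1$,
$$R\int b(\xi/R)|\widehat{\phi1_K}(\xi)|^2d\xi=(2\pi)^{d-1}\int_{\partial K}\phi^2\int_\R\tilde b(tn)\,dt\,d\sigma+O\big(\|\tilde b\|_{C^{10}}R^{-1/2}\big).$$
In particular,
\begin{equation}\label{dyadic}
\int_{R\le|\xi|\le2R}|\widehat{\phi1_K}(\xi)|^2d\xi\lesssim R^{-1}.
\end{equation}
\end{lem}

\begin{proof}
Normalize $\|\tilde b\|_{C^{10}}=1$. The Fourier transform $k$ of $\tilde b$ satisfies $|k(z)|+|\nabla k(z)|\lesssim(1+|z|)^{-10}$. We have $i\xi\,\widehat{\phi1_K}=\widehat{1_K\nabla\phi}-\widehat{\phi n\,d\sigma}$, and
\begin{equation}\label{kernel}
R^{-1}\int\tilde b(\xi/R)|\widehat{\phi n\,d\sigma}|^2d\xi=R^{d-1}\iint k(R(x-y))\,\phi(x)\phi(y)\,n(x)\cdot n(y)\,d\sigma(y)d\sigma(x).
\end{equation}
By convexity $\sigma(B(x,r))\lesssim r^{d-1}$. So \eqref{kernel}, with a fixed bump in place of $\tilde b$, gives $\int_{|\xi|\le5R}|\widehat{\phi n\,d\sigma}|^2\lesssim R$. Since $\|\widehat{1_K\nabla\phi}\|_2\lesssim1$, the left side in the lemma differs from \eqref{kernel} by $O(R^{-1/2})$.

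Replacing $\phi(y)$ by $\phi(x)$ in \eqref{kernel} costs $O(R^{-1})$. With $n=n(x)$, the divergence theorem gives
$$R^{d-1}\int k(R(x-y))\,n\cdot n(y)\,d\sigma(y)=-\int_{\{z:\,x-z/R\in K\}}\partial_nk(z)\,dz.$$
The domain lies in the half-space $z\cdot n\ge0$. Over the whole half-space the right side would be $\int_{n^\perp}k=(2\pi)^{d-1}\int_\R\tilde b(tn)\,dt$. It remains to bound the missing part, integrated over $x$.

The slab $0\le z\cdot n\le R^{-1/2}$ contributes $O(R^{-1/2})$. For the rest, fix $z\ne0$. The length of the chord of $K$ parallel to $z$ is a concave function on the projection of $K$ to $z^\perp$, and is $\gtrsim1$ at the origin. So it is below $|z|/R$ on a set of measure $\lesssim|z|/R$. Projecting $\partial K$ to $z^\perp$, we get
$$\sigma\{x:\ z\cdot n(x)\ge R^{-1/2},\ x-z/R\notin K\}\lesssim R^{1/2}|z|\cdot|z|/R.$$
Integration against $|\nabla k(z)|\,dz$ gives $O(R^{-1/2})$.
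\end{proof}

By Plancherel's theorem and \eqref{dyadic}, for all $k>0$,
\begin{equation}\label{total}
\int_{S^{d-1}}\int_\R|\D_kA_u|^2ds\,du=\frac1\pi\int\sin^8(k|\xi|)\,|\xi|^{1-d}|F_K(\xi)|^2d\xi\lesssim k^d.
\end{equation}
As in \cite{BT22}, a finite difference isolates the cap: $\D_kA_u(s)=A_u(s-4k)/16$ when $3k<s-h_K(u)<4k$. Thus \eqref{total} and Cauchy--Schwarz give
\begin{equation}\label{caps}
\int_{S^{d-1}}\big|\{x\in K:\ h_K(u)-x\cdot u\le k\}\big|^2du\lesssim k^{d+1}.
\end{equation}

\subsection{One cap}
For $\eta\ne0$ define
$$q_\eta(x):=h_K(\eta)-x\cdot\eta,\qquad C(\eta):=\{x\in K:q_\eta(x)\le5\},$$
and the norm $\|\xi\|_\eta:=W_{C(\eta)}(\xi)$. Let $\mathcal B(\eta,r):=\{\eta':\|\eta'-\eta\|_\eta\le r\}$, and let $r_0$ be a small absolute constant.

Suppose $\eta\in\mathcal B(\eta_0,r_0)$, and pick $x_0\in K$ with $q_{\eta_0}(x_0)=0$. For $x\in K$ the point $x_0+(x-x_0)/(1+q_{\eta_0}(x))$ is in $C(\eta_0)$, so
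$$|(\eta-\eta_0)\cdot(x-x_0)|\le r_0(1+q_{\eta_0}(x)).$$
This implies $0\le q_\eta(x_0)\le r_0$, and then
\begin{equation}\label{slow}
|q_\eta-q_{\eta_0}|\le r_0(2+q_{\eta_0})\quad\text{on }K.
\end{equation}
Hence $C(\eta)$ lies between the images of $C(\eta_0)$ under the homotheties with center $x_0$ and ratios $4/5$ and $6/5$. In particular,
\begin{equation}\label{slow2}
|C(\eta)|\approx|C(\eta_0)|,\qquad\tfrac12\|\cdot\|_{\eta_0}\le\|\cdot\|_\eta\le2\|\cdot\|_{\eta_0}.
\end{equation}

Fix $0<k_0\le1/8$ and put
$$E(\eta):=\sup_{0<k\le k_0}\int_{h_K(\eta)-3}^{h_K(\eta)-1}|\D_kA_\eta(s)|^2ds.$$
We claim that, if $W_K(\eta_0)\ge5$, then
\begin{equation}\label{one-cap}
\frac1{|\mathcal B(\eta_0,r_0)|}\int_{\mathcal B(\eta_0,r_0)}E(\eta)\,d\eta\lesssim k_0^{d+1/4}|C(\eta_0)|^2.
\end{equation}

Under an affine map of $K$ and the dual linear map of $\eta$, both sides are multiplied by the same factor. So we may blow up the cap $C_0:=C(\eta_0)$ and assume $B(0,1)\subset C_0\subset B(0,3)$. As $q_{\eta_0}$ ranges over $[0,5]$ on $C_0$, we have $|\eta_0|\approx1$, and also $\|\cdot\|_{\eta_0}\approx|\cdot|$.

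Let $\phi:=\phi_0\circ q_{\eta_0}$, where $\phi_0\in C_0^\infty((1/8,9/2))$ equals $1$ on $[1/4,4]$. Only points with $1/2\le q_\eta\le7/2$ enter $E(\eta)$, and by \eqref{slow} we have $1_K=\phi1_{C_0}$ there. Since $\sin^8(kr)\le(k_0|r|)^{d+1/4}$,
$$E(\eta)\le k_0^{d+1/4}\int_\R|r|^{d+1/4}|\widehat{\phi1_{C_0}}(r\eta)|^2dr.$$
So the left side of \eqref{one-cap} is
\begin{equation}\label{cone}
\lesssim k_0^{d+1/4}\int_{\mathcal C}|\xi|^{5/4}|\widehat{\phi1_{C_0}}(\xi)|^2d\xi,
\end{equation}
where $\mathcal C$ is a double cone of aperture $O(r_0)$ around $e:=\eta_0/|\eta_0|$.

If $n$ is an outer normal of $C_0$ at $x\in\supp\phi$, then
$$1\lesssim e\cdot(x_0-x)\le(e-n)\cdot(x_0-x)\le6|e-n|.$$
Using a point of $C_0$ with $q_{\eta_0}=5$ instead of $x_0$, we get $|e+n|\gtrsim1$. So, for small $r_0$, there is a cutoff $b\ge0$, equal to $1$ on $\mathcal C\cap\{1\le|\xi|\le2\}$, for which the main term in Lemma \ref{lem-planch}, applied to $C_0$, vanishes. Therefore $\int_{\mathcal C\cap\{r\le|\xi|\le2r\}}|\widehat{\phi1_{C_0}}|^2\lesssim r^{-3/2}$ for $r\ge1$. The integral in \eqref{cone} is thus $O(1)$, which proves \eqref{one-cap}.

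\subsection{Summation over caps}
We use a covering argument of the kind familiar from \cite{BL88}. Let $t\ge24/R$, $k_0:=3/(Rt)$, and
$$\Omega:=\{\eta:\ 1/t\le|\eta|\le3/t,\ W_K(\eta)\ge5\}.$$
Choose a maximal family $\eta_i\in\Omega$ for which the sets $\mathcal B(\eta_i,r_0/10)$ are disjoint. By \eqref{slow2} the sets $\mathcal B(\eta_i,r_0)$ cover $\Omega$. On each of them \eqref{slow} gives $W_K(\eta)\ge W_K(\eta_i)/2$, so $|\eta|\gtrsim1/t$. Now \eqref{one-cap}, \eqref{slow2} and \eqref{caps} yield
\begin{equation}\label{sum-caps}
\int_\Omega E\lesssim k_0^{d+1/4}\int_{|\eta|\gtrsim1/t}|C(\eta)|^2d\eta\lesssim(Rt)^{-d-1/4}\,t.
\end{equation}

For $ru\in\Omega$, the choice $k=r/R$ shows that
$$E(ru)\ge r^{-1}\int_{h_K(u)-3/r}^{h_K(u)-1/r}|\D_{1/R}A_u(s)|^2ds.$$
Suppose the depth $q=h_K(u)-s$ satisfies $t\le q\le\min\{2t,W_K(u)/2\}$. Then, for every $r\in[5/(2q),3/q]$, we have $ru\in\Omega$ and $s$ is in the range of this integral. Integrating in polar coordinates and using \eqref{sum-caps}, we find that such pairs $(u,s)$ contribute $O(R^{-d}(Rt)^{-1/4})$ to $\iint|\D_{1/R}A_u|^2$.

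Replacing $u$ by $-u$ handles the other endpoint. We multiply by $(Rt)^{1/8}$ and sum over dyadic $t$. The region $\varrho\le24/R$ is covered by \eqref{total}. This proves Theorem \ref{thm-tail}.

\section{Weighted zero counts}\label{sec-zeros}

In this section $K\in\K$, $F:=F_K$, $m:=2d-2$, and $R$ is large. Given $u\in S^{d-1}$, we write points of $\C^d$ as $zu+w$, with $z\in\C$ and $w\in u^\perp\otimes\C\cong\R^m$. Let
$$T_u(L,t):=\{zu+w:\ |z|\le L,\ |w|\le t\}.$$
The measures
$$\lambda_{u,v}:=\frac2\pi\partial_u\bar\partial_v\log|F|,\qquad\lambda_u:=\lambda_{u,u},$$
are supported on $\{F=0\}$ and form a positive semidefinite Hermitian form in $(u,v)$. So they obey the Cauchy--Schwarz inequality, and $\lambda_{u+v}\le2\lambda_u+2\lambda_v$. By Fubini's theorem, $\lambda_u$ is the integral over $w$ of the counting measure of the zeros of $z\mapsto F(zu+w)$. Let $\lambda_\perp$ be the sum of $\lambda_v$ over an orthonormal basis of $u^\perp$.

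\subsection{Uniform bounds near a real line}
Define
$$V_u(z):=\log|K|+h_K(u\Im z)-\log|F(zu)|\ge0.$$

\begin{lem}\label{lem-count}
Let $u\in S^{d-1}$. For $r\ge2$ and $|y|\le r$,
\begin{equation}\label{V}
\int_{-r}^rV_u(x+iy)\,dx\lesssim r\log r.
\end{equation}
For $t>0$ and $\chi\in C_0^\infty(\C)$, with $B_t$ the ball of radius $t$ in $\R^m$,
\begin{equation}\label{along}
\frac1{|B_t|}\int_{|w|\le t}\chi(z)\,d\lambda_u=\frac{W_K(u)}{2\pi}\int_\R\chi\,dx+O\Big(\int|\Delta\chi|\,(t+V_u)\,dA\Big).
\end{equation}
For $t>0$ and Borel $\chi\ge0$,
\begin{equation}\label{across}
\int_{|w|\le t}\chi(z)\,d\lambda_\perp\lesssim t^{m-2}\int\chi\,(t+V_u)\,dA.
\end{equation}
Finally, for large $\rho$,
\begin{equation}\label{many}
\lambda_u(\{|\zeta|\le\rho/2\})\gtrsim\rho^{m+1}.
\end{equation}
\end{lem}

\begin{proof}
In the upper half-plane $V_u=-\log|f|$, where $f(z):=e^{izh_K(u)}F(zu)/|K|$ is holomorphic and bounded by $1$. At $z=2ir$ the integrand defining $f$ is positive, and the cap of depth $1/r$ alone gives $f(2ir)\gtrsim r^{-d}$. So, for $0\le y\le r$,
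$$\int V_u(x+iy)P_{2r-y}(x)\,dx\le V_u(2ir)\lesssim\log r.$$
Together with the same bound for $-u$, this is \eqref{V}.

By subharmonicity, the mean of $\log|F(zu+w)|$ over $|w|\le t$, or over $|w|=t$, lies between $\log|F(zu)|$ and $\log|K|+h_K(u\Im z)+10t$. Pairing with $\Delta\chi$ gives \eqref{along}, because the Laplacian of $h_K(u\Im z)$ is $W_K(u)\,dx$ on $\R$. Jensen's formula in $w$, on the ball of radius $2t$, gives \eqref{across}. For \eqref{many}, use \eqref{along} with a bump of radius $\rho/4$ and with $t$ a small constant multiple of $\rho$.
\end{proof}

\subsection{Widening a tube}
Let $\theta\le1$ be a continuous function on $\C^d$ such that $-\theta$ is plurisubharmonic and $\theta\ge0$ on $\{|\zeta|\le10R\}$. All test functions below are supported in this ball. Put
$$\mu_u:=\theta\lambda_u.$$

For orthonormal $u,v\in\R^d$ and smooth compactly supported $\chi(z),\Gamma(w)\ge0$, we have
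\begin{equation}\label{basic}
\int\chi\,\Delta_v\Gamma\,d\mu_u+\int\Gamma\,\Delta\chi\,d\mu_v\le2\int\theta\,|\nabla\chi|\,|\nabla\Gamma|\,d|\lambda_{u,v}|,
\end{equation}
where $\Delta_v$ is the Laplacian along $\C v$. This is the integration by parts used by Bedford and Taylor \cite{BT76}. Indeed, let
$$[f,g]:=f_{u\bar u}g_{v\bar v}+f_{v\bar v}g_{u\bar u}-2\Re(f_{u\bar v}g_{v\bar u}),$$
which is nonnegative for smooth plurisubharmonic $f,g$. If $\theta$ and $g=\log|F|$ are replaced by mollifications, then $\int\theta\,[\chi\Gamma,g]=\int\chi\Gamma\,[\theta,g]\le0$. Passing to the limit gives \eqref{basic}. Since the $w$-marginal of $\chi\lambda_u$ is absolutely continuous, \eqref{basic} extends to $\Gamma\in C^{1,1}$.

\begin{lem}\label{lem-widen}
Let $R^{-10}\le t\le\rho\le R$, and let $0\le\chi\in C_0^\infty(\{|z|<3R\})$. Then
\begin{multline*}
\rho^{-m}\int_{|w|\le\rho}\chi^2d\mu_u\lesssim t^{-m}\int_{|w|\le t}\chi^2d\mu_u\\
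+\int\big(|\nabla\chi|^2+\chi|\Delta\chi|\big)\big(\rho+R^{1/9}V_u\big)\,dA.
\end{multline*}
\end{lem}

\begin{proof}
Put $s:=\max\{|w|,t\}$ and $\omega:=(s/\rho)^{1/100}s^{-m}1_{B_\rho}$. Then $\int\omega\lesssim1$, and $\omega\ge\rho^{-m}$ on $B_\rho$. Let $\Gamma$ be the radial $C^{1,1}$ function, vanishing outside $B_\rho$, with
$$\Delta\Gamma=\omega-c_0t^{-m}1_{B_t},$$
where $c_0\lesssim1$ makes the integral of the right side zero. The right side has nonpositive integral over every ball centered at $0$. So $\Gamma$ is radially nonincreasing, hence nonnegative, and $|\nabla\Gamma|\lesssim s^{1-m}$. It follows that
$$\Gamma+|\nabla\Gamma|^2/\omega\lesssim(\rho/s)^{1/100}s^{2-m}\quad\text{on }B_\rho.$$

Apply \eqref{basic} to $\chi^2$ and $\Gamma$, and sum over an orthonormal basis of $u^\perp$. By Cauchy--Schwarz the right side is at most
$$\frac12\int\chi^2\omega\,d\mu_u+C\int_{|w|\le\rho}|\nabla\chi|^2\frac{|\nabla\Gamma|^2}{\omega}\,d\lambda_\perp.$$
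Absorbing the first term, we get
$$\int\chi^2\omega\,d\mu_u\lesssim t^{-m}\int_{|w|\le t}\chi^2d\mu_u+\int_{|w|\le\rho}\big(|\nabla\chi|^2+\chi|\Delta\chi|\big)(\rho/s)^{1/100}s^{2-m}d\lambda_\perp.$$
Split the last integral dyadically in $s$ and use \eqref{across}, noting that $(\rho/t)^{1/100}\le R^{1/9}$.
\end{proof}

\subsection{From two directions to a plane}

\begin{lem}\label{lem-plane}
Let $2\le\Lambda\le R^{1/4}$, $\rho:=R/\Lambda^2$ and $R^{-10}\le t\le\rho$. Suppose that
\begin{equation}\label{sparse}
\mu_u(T_u(R,t))\le t^m\rho/\log\Lambda
\end{equation}
holds for two directions $u,u'\in S^{d-1}$, and that $\alpha:=|u\wedge u'|\ge2/\Lambda$. Then, for every unit vector $e$ in their real span,
$$\mu_e(\{|\zeta|\le\rho/2\})\lesssim\Big(\frac{\log(2/\alpha)}{\log\Lambda}\Big)^{1/2}\rho^{m+1}.$$
\end{lem}

\begin{proof}
Write $\gamma:=1/\log\Lambda$ and $l:=\log(2/\alpha)$, so that $l\gamma\le1$. Let $\chi$ be a fixed smooth function of $\gamma\log(R/|z|)$, equal to $1$ for $|z|\le R/\Lambda$ and to $0$ for $|z|\ge R$. Then $|\nabla\chi|^2+|\Delta\chi|\lesssim\gamma^2|z|^{-2}$. Lemma \ref{lem-widen} and \eqref{V} give
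$$\mu_u(T_u(R/\Lambda,2\rho))\lesssim\gamma\rho^{m+1},$$
and the same holds for $u'$.

Put $L:=\rho/\alpha\le R/(2\Lambda)$ and $T:=T_u(L,\rho)$, so that $T\subset T_{u'}(2L,2\rho)$. The unit vector $v:=(u'-(u\cdot u')u)/\alpha$ is orthogonal to $u$, and $\lambda_v\le2\alpha^{-2}(\lambda_u+\lambda_{u'})$. Therefore
\begin{equation}\label{on-T}
\mu_u(T)\lesssim\gamma\rho^{m+1},\qquad\mu_v(T)\lesssim\gamma L^2\rho^{m-1}.
\end{equation}

It remains to carry the second bound to the center of $T$. Let $\chi_0$ be a smooth cutoff, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. We use \eqref{basic} with
$$\chi(z):=\log(1+|z|^2/\rho^2)\,\chi_0(|z|/L),\qquad\Gamma(w):=\chi_0(|w|/\rho).$$
Here
$$\chi\lesssim l,\qquad|\nabla\chi|\lesssim\frac1{\rho+|z|}+\frac lL,\qquad\Delta\chi\ge\rho^{-2}1_{\{|z|\le\rho/2\}}-ClL^{-2}.$$
By \eqref{across}, \eqref{V} and \eqref{on-T}, $\int_T|\nabla\chi|^2d\mu_v\lesssim(l+l^2\gamma)\rho^{m-1}\lesssim l\rho^{m-1}$. Hence
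\begin{align*}
\rho^{-2}\mu_v(\{|\zeta|\le\rho/2\})&\lesssim lL^{-2}\mu_v(T)+l\rho^{-2}\mu_u(T)+\rho^{-1}\mu_u(T)^{1/2}(l\rho^{m-1})^{1/2}\\
&\lesssim(l\gamma)^{1/2}\rho^{m-1}.
\end{align*}
As $\lambda_e\le\lambda_u+\lambda_v$, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm-R}}\label{sec-R}

Write $F:=F_K$ and $G:=F_H$. We use Section \ref{sec-zeros} with the weight
$$\theta=\theta_H:=\min\big\{1,\ R^{-3}(101R-\log|G|)\big\},$$
which has the required properties. Let $a>0$ be a sufficiently small absolute constant, and set
\begin{equation}\label{parameters}
\kappa:=R^{-a},\quad Y:=\kappa^{200}R,\quad\varepsilon:=\kappa^{401},\quad t:=\varepsilon R,\quad\Lambda:=\kappa^{-1/3},\quad\rho:=R/\Lambda^2.
\end{equation}
The only condition on $a$ is that finitely many fixed powers of $1/\kappa$, occurring below, are at most $R^{1/1000}$. Throughout, $R$ is large.

\subsection{The two amplitudes}
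For $u\in S^{d-1}$ let $c_K(u):=(h_K(u)-h_K(-u))/2$ and $\tau=\tau(u):=W_K(u)/2+5/R$. Define
$$\Phi(z):=\sin^4(z/R)\,e^{izc_K(u)}F(zu),\qquad\Psi(z):=\sin^4(z/R)\,e^{izc_H(u)}G(zu).$$
Then $\Phi$ is the Fourier transform of the real function $f_u(s):=\D_{1/R}A_u(s+c_K(u))$, which is supported in $[-\tau,\tau]$. By \eqref{hyp}, the corresponding function for $\Psi$ is supported in the same interval. Put
$$a_\pm(u,x):=e^{\pm i\tau x}\int\frac{\tau\pm s}{2\tau}f_u(s)e^{-ixs}ds,$$
and define $b_\pm$ in the same way from $\Psi$. Then
\begin{equation}\label{split}
\Phi(x)=a_+e^{-i\tau x}+a_-e^{i\tau x},\qquad\Psi(x)=b_+e^{-i\tau x}+b_-e^{i\tau x}.
\end{equation}
Let
$$\ba:=(a_+,a_-,b_+,b_-),\qquad I:=|a_+|^2-|b_+|^2,$$
$$\mathcal O_y(u,x):=\int|\ba(u,x+r)-\ba(u,x)|^2P_y(r)\,dr.$$

For $|s|\le\tau$ we have
$$|e^{ir(\tau\mp s)}-1|^2\Big(\frac{\tau\pm s}{2\tau}\Big)^2\lesssim\big((1+|r|)(\tau-|s|)\big)^{1/8}.$$
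So Plancherel's theorem and Theorem \ref{thm-tail}, applied to $K$ and to $H$, give
\begin{equation}\label{osc}
\iint|\ba|^2dx\,du\lesssim R^{-d},\qquad\iint\mathcal O_y\,dx\,du\lesssim(y/R)^{1/8}R^{-d},\quad y\ge1.
\end{equation}

Define
$$Q:=\kappa^7|\ba|^2+R^{-6}+\kappa^{-15}\mathcal O_Y+R^{1/16}P_Y*\mathcal O_1,$$
with convolution in $x$. By \eqref{osc} and \eqref{parameters},
\begin{equation}\label{Q}
\int_{S^{d-1}}\int_{-2R}^{2R}Q\,dx\,du\lesssim\kappa^7R^{-d}.
\end{equation}
We call $(u,x)$ \emph{admissible} if $|x|\le2R$ and $|I(u,x)|>Q(u,x)$. This condition is even in $x$, because $\ba(u,-x)=\overline{\ba(u,x)}$.

\begin{lem}\label{lem-thin}
If $(u,x)$ is admissible and $t_0:=R^{-10}$, then
$$t_0^{-m}\mu_u\big(\{zu+w:\ |z-x|\le4Y,\ |w|\le t_0\}\big)\lesssim\kappa Y.$$
\end{lem}

\begin{proof}
We omit $u$ from the notation. Since $Q(x)<|I(x)|\le|\ba(x)|^2$,
$$|\ba(x)|\ge R^{-3},\quad\mathcal O_Y(x)\le\kappa^{15}|\ba(x)|^2,\quad P_Y*\mathcal O_1(x)\le R^{-1/16}|\ba(x)|^2.$$
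Let $\mathcal G$ be the set of $x'\in[x-5Y,x+5Y]$ with
$$|\ba(x')-\ba(x)|\le\kappa^7|\ba(x)|/10,\qquad\mathcal O_1(x')\le R^{-1/32}|\ba(x)|^2.$$
By Chebyshev's inequality, its complement in this interval has measure $O(\kappa Y)$.

Fix $x'\in\mathcal G$, and let $a_\pm,b_\pm,\ba,I$ denote the values at $x'$. Then $|\ba|\approx|\ba(x)|$ and $|I|\ge\kappa^7|\ba|^2/2$. By \eqref{hyp}, $|\Phi|^2-|\Psi|^2=O(e^{-R^4})$ on $[x',x'+\pi/\tau]$. Freezing the coefficients in \eqref{split} and averaging over this interval gives
$$J:=|a_+|^2+|a_-|^2-|b_+|^2-|b_-|^2=O(R^{-1/64}|\ba|^2).$$
Since $|a_+b_-|^2-|a_-b_+|^2=I(|b_+|^2+|b_-|^2)-J|b_+|^2$, the determinant $D:=a_+b_--a_-b_+$ satisfies $|D|\gtrsim\kappa^7|\ba|^2$. Consider
$$E(z):=D^{-1}e^{i\tau z}\big(b_-\Phi(z)-a_-\Psi(z)\big)-1.$$
By \eqref{split}, $|E(r)|\lesssim\kappa^{-7}|\ba(r)-\ba|/|\ba|$ for real $r$. Therefore
$$\int|E(r)|P_1(r-x')\,dr\lesssim\kappa^{-7}R^{-1/64}.$$

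The function $E$ is the Fourier transform of a finite measure on $[-2\tau,0]$. So $E(\cdot+iy)=E*k*P_y$ for $y>0$, with $k$ a fixed Schwartz function, and $|k*P_y|\lesssim P_{1+y}$. Put $\ell:=R^{1/200}$. For $|z-x'|\le\ell$ and $\Im z\ge0$ we obtain
$$|E(z)|\le C\ell^2\kappa^{-7}R^{-1/64}\le1/2.$$
In the lower half-plane the same argument applies to $D^{-1}e^{-i\tau z}(a_+\Psi-b_+\Phi)-1$. Thus
\begin{equation}\label{no-common}
|\Phi(z)|+|\Psi(z)|\ge R^{-4}e^{\tau|\Im z|},\quad|z-x'|\le\ell.
\end{equation}

For $|w|\le t_0$ we have $|F(zu+w)-F(zu)|\lesssim t_0e^{h_K(u\Im z)}$. Also $h_K(uy)-c_K(u)y=W_K(u)|y|/2\le\tau|y|$. The same bounds hold for $G$ and $H$. So, if $F(zu+w)=0$ and $|z-x'|\le\ell$, then $\Phi(z)$ is negligible in \eqref{no-common}, and
$$|G(zu+w)|\gtrsim R^{-4}e^{h_H(u\Im z)}\ge R^{-4}.$$
Hence $\theta\lesssim R^{-2}$ at all zeros with $z$ within $\ell$ of $\mathcal G$. By \eqref{along} and \eqref{V}, these contribute $O(R^{-2}Y)$ to the quantity in the lemma.

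For the other zeros, choose a smooth $0\le\chi\le1$ that is supported in $|z-x|\le5Y$, vanishes on $\mathcal G$, and equals $1$ at the points of $\{|z-x|\le4Y\}$ at distance at least $\ell$ from $\mathcal G$. We can arrange $|\Delta\chi|\lesssim\ell^{-2}1_{\{|\Im z|\le\ell\}}+Y^{-2}$. By \eqref{along} and \eqref{V}, these zeros contribute
$$\lesssim\kappa Y+\ell^{-1}R\log R\lesssim\kappa Y.\qedhere$$
\end{proof}

\subsection{Existence of admissible points}
A single ray need not contain admissible points at most radii. We shall instead collect them from a narrow cone of rays.

Take a smooth partition of unity $\{\psi_j\}$ on $S^{d-1}$ at scale $\varepsilon$, with $\psi_j$ supported within distance $\varepsilon$ of $u_j\in S^{d-1}$, and put
$$p_j:=\int\psi_j\,d(S_K-S_H).$$
Fix a nonzero bump $0\le\beta\le1$ supported in $[-1/2,1/2]$. For integers $k$ with $2\kappa R\le kY\le R$, let $\beta_k(x):=\beta(x/Y-k)$ and
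$$\omega_k:=(2\pi)^{d-1}\int_0^\infty\beta_k(Rr)\frac{\sin^8r}{r^{d+1}}\,dr.$$
Then $\omega_k\gtrsim\kappa^5Y/R$ and $\sum_k\omega_k\lesssim1$. We claim that
\begin{equation}\label{equi}
\sum_{j,k}\Big|R^d\iint\psi_j\beta_k\,I\,dx\,du-\omega_kp_j\Big|\lesssim\varepsilon.
\end{equation}

Let $\phi_u(y):=\frac12+(y\cdot u-c_K(u))/(2\tau(u))$. This is an affine function of $y$ whose coefficients are Lipschitz in $u$. Since $a_+e^{-i\tau x}=\frac12\Phi+\frac i{2\tau}\Phi'$, on the support of $\psi_j\beta_k$ we have
$$|a_+(u,x)|^2=\sin^8(x/R)\Big(|\widehat{\phi_{u_j}1_K}(xu)|^2+O\big(\varepsilon(|F|^2+|\nabla F|^2)(xu)\big)\Big).$$
By \eqref{dyadic}, the error terms contribute $O(\varepsilon)$ to \eqref{equi}. For the main term we apply Lemma \ref{lem-planch} with
$$b(\xi):=\psi_j(\xi/|\xi|)\,\beta_k(R|\xi|)\,|\xi|^{1-d}\sin^8|\xi|.$$
It shows that the contribution of the main term to $R^d\iint\psi_j\beta_k|a_+|^2$ is
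$$\omega_k\int_{\partial K}\phi_{u_j}^2\big(\psi_j(n)+\psi_j(-n)\big)\,d\sigma+O(\kappa^{-C}R^{-1/2}).$$
Here $\phi_{u_j}=1+O(\varepsilon)$ where $\psi_j(n)\ne0$, and $\phi_{u_j}=O(\varepsilon)$ where $\psi_j(-n)\ne0$. So this equals $\omega_k\int\psi_j\,dS_K$, up to errors whose sum over the $O(\kappa^{-C})$ pairs $(j,k)$ is $O(\varepsilon)$. The same computation for $b_+$ and $H$ gives \eqref{equi}.

Call $(j,k)$ \emph{empty} if the support of $\psi_j\beta_k$ contains no admissible point. On such a support $|I|\le Q$. Thus \eqref{Q} and \eqref{equi} give
$$\sum_{(j,k)\text{ empty}}\omega_k|p_j|\lesssim\kappa^7.$$
Call $j$ \emph{good} if $(j,k)$ is empty for at most $\kappa R/Y$ values of $k$. It follows that
\begin{equation}\label{bad-j}
\sum_{j\text{ not good}}|p_j|\lesssim\kappa.
\end{equation}

\begin{lem}\label{lem-good}
If $j$ is good, then $u_j$ satisfies \eqref{sparse}, with the parameters in \eqref{parameters}.
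\end{lem}

\begin{proof}
Since $\kappa R=\rho/\Lambda$, it suffices to show that $t^{-m}\mu_{u_j}(T_{u_j}(R,t))\lesssim\kappa R$. By \eqref{along} and \eqref{V}, the part of the tube with $|\Im z|\ge Y$ contributes $\lesssim(R/Y)^2(t+\log R)\lesssim\kappa R$. The rest is covered, with bounded overlap, by the sets
$$U_k:=\{zu_j+w:\ |z-kY|\le2Y,\ |w|\le t\},\qquad|k|Y\le R.$$
Each has $t^{-m}\lambda_{u_j}(U_k)\lesssim Y$ by \eqref{along}. So those with $|k|Y<2\kappa R$, or with $(j,|k|)$ empty, contribute $O(\kappa R)$ in total.

For any other $k$ there is an admissible $(u,x)$ with $|u-u_j|\le\varepsilon$ and $|x-kY|\le Y/2$. In the coordinates attached to $u$,
$$U_k\subset\{zu+w:\ |z-x|\le3Y,\ |w|\le3t\}.$$
Apply Lemma \ref{lem-widen} between the radii $t_0$ and $3t$, with a bump equal to $1$ on $|z-x|\le3Y$ and supported in $|z-x|\le4Y$. By Lemma \ref{lem-thin} and \eqref{V},
$$t^{-m}\mu_u(U_k)\lesssim\kappa Y+t+R^{1/9}(R/Y)^2\log R\lesssim\kappa Y.$$
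These bounds sum to $O(\kappa R)$. Finally,
$$\mu_{u_j}\le2\mu_u+2\varepsilon^2(\lambda_{u_j}+\lambda_\perp),$$
where $\lambda_\perp$ refers to $u_j$. By Lemma \ref{lem-count}, the last term gives $T_{u_j}(2R,t)$ a mass $\lesssim\varepsilon^2t^{m-1}R^2=\varepsilon Rt^m$.
\end{proof}

\subsection{Conclusion}
We use the stability theorem for Minkowski's problem due to Hug and Schneider \cite{HS02}; see also \cite[Section 8.5]{Sch14}. For $K,H\in\K$ it states that
\begin{equation}\label{HS}
\min_xd_{\mathcal H}(K,H+x)\lesssim d_P(S_K,S_H)^{1/d},
\end{equation}
where $d_P$ is the L\'evy--Prokhorov distance.

Let $N\ge2$ be an absolute constant, to be chosen, and put $\alpha_0:=\Lambda^{-1/N}$. Suppose first that $|u_j\wedge u_{j'}|<\alpha_0$ for all good $j,j'$. Then all good $u_j$ lie within $O(\alpha_0)$ of $\pm u_*$, for some $u_*\in S^{d-1}$. By \eqref{bad-j} there are $p_+,p_-\in\R$ such that
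$$\int f\,d(S_K-S_H)=p_+f(u_*)+p_-f(-u_*)+O(\alpha_0)$$
for every $1$-Lipschitz function $f$ with $|f|\le1$.

Surface area measures have barycenter $0$, so $f(u)=u\cdot u_*$ gives $p_+-p_-=O(\alpha_0)$. Lemma \ref{lem-planch} with $\phi=1$ and $b$ radial, together with \eqref{hyp}, shows that the total masses of $S_K$ and $S_H$ differ by $O(R^{-1/2})$. So $f=1$ gives $p_++p_-=O(\alpha_0)$. Hence the integral is $O(\alpha_0)$ for all such $f$. Testing with $f=(\alpha_0^{1/2}-d_E)_+$, where $d_E$ is the distance to a closed set $E$, we get $d_P(S_K,S_H)\lesssim\alpha_0^{1/2}$. Then \eqref{HS} gives
\begin{equation}\label{done}
\dist(K,H)\lesssim\alpha_0^{1/6}=R^{-a/(18N)}.
\end{equation}

Otherwise two good directions satisfy $|u_j\wedge u_{j'}|\ge\alpha_0$. By Lemmas \ref{lem-good} and \ref{lem-plane}, they span a plane $\Pi_H\subset\R^d$ such that
\begin{equation}\label{plane}
\int_{|\zeta|\le\rho/2}\theta_H\,d\lambda_e\lesssim N^{-1/2}\rho^{m+1},\quad\forall\,e\in\Pi_H\cap S^{d-1}.
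\end{equation}
The implicit constant does not depend on $N$, once $R$ is large in terms of $N$.

The hypothesis \eqref{hyp} is unchanged when $H$ is replaced by $-H$. So either \eqref{done} holds, or \eqref{plane} holds both for $H$ and for $-H$, with planes $\Pi_H$ and $\Pi_{-H}$. We rule out the second possibility.

Since $d\le3$, the two planes contain a common unit vector $e$. At a zero $\zeta$ of $F_K$ with $|\zeta|\le10R$, \eqref{hyp} gives
$$|F_H(\zeta)F_{-H}(\zeta)|=|X(\zeta)|\le e^{-R^4}.$$
One of the two factors is therefore at most $e^{-R^3}$, and so $\theta_H(\zeta)+\theta_{-H}(\zeta)\ge1$. By \eqref{many} and \eqref{plane},
$$\rho^{m+1}\lesssim\lambda_e(\{|\zeta|\le\rho/2\})\lesssim N^{-1/2}\rho^{m+1}.$$
This is false for a sufficiently large absolute $N$. Hence \eqref{done} holds, and Theorem \ref{thm-R} is proved.

\section{An example in dimension three}\label{sec-example}

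We prove Theorem \ref{thm-sharp} by putting two ripples on the unit sphere. Both oscillate in the third coordinate, one at frequency $n$ and the other at frequency $2n$.

We work in the Gevrey class $G^2$, which consists of the functions whose derivatives of order $k$ are bounded by $C^{k+1}(k!)^2$ on compact sets. This class contains cutoff functions and is closed under products, nonvanishing quotients and composition. The implicit function theorem holds in it \cite{Kom79}.

Fix a small $r_1>0$ and radial functions $\varphi,a\in G^2(\R^2)$ such that
\begin{itemize}
\item $|\nabla\varphi|\le1/4$ everywhere, and $\varphi(p)=\sqrt{1-|p|^2}$ for $|p|\le2r_1$;
\item $a(0)=1$, and $a$ is supported in $|p|\le r_1$.
\end{itemize}
For $s_1,s_2\in\{\pm1\}$, let $K_{s_1,s_2}$ be obtained from the unit ball by replacing its boundary near $\pm e_1$ and near $\pm e_2$ with the graphs
\begin{align*}
y_1&=\pm\varphi(y_2,y_3)+s_1\epsilon\,a(y_2,y_3)\cos(ny_3),\\
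y_2&=\pm\varphi(y_1,y_3)+s_2\epsilon\,a(y_1,y_3)\cos(2ny_3).
\end{align*}
The perturbation is $O_k(\epsilon n^k)$ in $C^k$. As $\epsilon\le n^{-3}$, for large $n$ these are smooth positively curved bodies in $\K_2$. Moreover $-K_{s_1,s_2}=K_{-s_1,-s_2}$. We take
$$K:=K_{1,1},\qquad H:=K_{1,-1}.$$

The point $(1+\epsilon)e_2\in K$ is at distance $\gtrsim\epsilon$ from $H$, and $(1+\epsilon)e_1\in K$ is at distance $\gtrsim\epsilon$ from $-H$. So $d_{\mathcal H}(K,x\pm H)\ge c\epsilon-|x|$. All the support functions equal $1$ on a fixed neighborhood of $e_3$ in $S^2$, so also $d_{\mathcal H}(K,x\pm H)\gtrsim|x|$. Together these give $\dist(K,H)\gtrsim\epsilon$.

The two perturbations have disjoint supports. Hence $1_{K_{s_1,s_2}}=b+s_1o_1+s_2o_2$, where $b$ is even and $o_1,o_2$ are odd. Convolving with the reflection, we find
\begin{equation}\label{difference}
g_K-g_H=-4\,o_1*o_2.
\end{equation}
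Explicitly, $o_1(y)=\frac12\sum_\pm\pm p_\pm(y;\epsilon\cos ny_3)$ almost everywhere, where
$$p_\pm(y;s):=1_{\{y_1<(\pm\varphi+sa)(y_2,y_3)\}}-1_{\{y_1<(\pm\varphi-sa)(y_2,y_3)\}}.$$
Similarly $o_2(y)=\frac12\sum_\pm\pm q_\pm(y;\epsilon\cos2ny_3)$, where $q_\pm$ is $p_\pm$ with $y_1$ and $y_2$ exchanged. So, for fixed $|x|\le4$, the value $o_1*o_2(x)$ is a linear combination of four integrals of the form
$$\mathcal I=\int_\R\mathcal A\big(y_3;\,\epsilon\cos ny_3,\,\epsilon\cos2n(x_3-y_3)\big)\,dy_3,$$
where, with independent signs,
$$\mathcal A(y_3;s,s'):=\iint p_\pm(y;s)\,q_\pm(x-y;s')\,dy_1\,dy_2.$$

For $r,r'$ in a fixed small interval around $0$, the map
$$(y_1,y_2)\mapsto\big(y_1-(\pm\varphi+ra)(y_2,y_3),\ \ x_2-y_2-(\pm\varphi+r'a)(x_1-y_1,x_3-y_3)\big)$$
is a diffeomorphism of $\R^2$, by the contraction principle. Its Jacobian $\mathcal J$ satisfies $|\mathcal J|\ge1/2$. Differentiating the indicator functions with respect to the parameters gives
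$$\mathcal A(y_3;s,s')=\int_{-s}^s\int_{-s'}^{s'}\frac{a(y_2,y_3)\,a(x_1-y_1,x_3-y_3)}{|\mathcal J|}\,dr'\,dr,$$
with the integrand evaluated at the unique zero $(y_1,y_2)$ of the map. This integrand is a $G^2$ function of $(x,y_3,r,r')$ that does not depend on $n$ or $\epsilon$. Therefore $|\partial_{y_3}^k\mathcal A|\le C^{k+1}(k!)^2$. Also $\mathcal A$ is odd in $s$ and vanishes for $|y_3|\ge r_1$.

The shift $y_3\mapsto y_3+\pi/n$ changes the sign of $\cos ny_3$ and preserves $\cos2n(x_3-y_3)$. So, for every integer $j$,
$$\mathcal I=(-1)^j\int_\R\mathcal A\big(y_3+j\pi/n;\,\epsilon\cos ny_3,\,\epsilon\cos2n(x_3-y_3)\big)\,dy_3.$$
Averaging over $0\le j\le k$ with weights $2^{-k}\binom kj$ produces a difference of order $k$ in the first argument of $\mathcal A$. Hence, for $k\le n$,
$$|\mathcal I|\lesssim(C/n)^k(k!)^2\le(Ck^2/n)^k.$$
We choose $k$ to be the integer part of a small multiple of $\sqrt n$. By \eqref{difference}, this gives $\|g_K-g_H\|_{L^\infty}\lesssim e^{-c\sqrt n}$, and Theorem \ref{thm-sharp} follows.

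\end{document}
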